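\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathcal{A}}
\newcommand\e{\mathrm{e}}
\newcommand\ii{\mathrm{i}}
\newcommand\dd{\mathrm{d}}
\newcommand\norm[1]{\left\|#1\right\|}
\newcommand\abs[1]{\left|#1\right|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Product Formulas of Arbitrary Order With Quasi-Polynomially Many Factors Based on Switching-Time Perturbations}
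\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A product formula approximates the flow of a sum by switching among the flows of the summands. The known constructions of arbitrary order $p$ use exponentially many factors. Formulas whose complex durations have positive real parts, as parabolic equations require, have been available only up to fixed orders. This paper removes both restrictions. The order conditions are reduced to polynomially many scalar equations, which are solved exactly by perturbing the durations under a fixed switching law. This yields real formulas of order $p$ with $\exp(O(\log^2p/\log\log p))$ factors. It also yields formulas of every order $p$ with $\exp(O(\log^2p))$ factors whose durations lie in any prescribed sector around the positive axis. As an application, the cost of Hamiltonian simulation by a single product formula becomes quasi-polynomial in $\log(1/\varepsilon)$, where $\varepsilon$ is the error. With unrestricted complex durations, $O(\log^6(1/\varepsilon))$ factors suffice. Every formula of order $p$ has more than $p^2/8$ factors.
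\end{abstract}

\begin{IEEEkeywords}
Product formulas, splitting methods, switched systems, order conditions, Hamiltonian simulation.
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}

\IEEEPARstart{P}{roduct} formulas, also called splitting methods, are basic tools in geometric integration \cite{bcm}, in the solution of parabolic equations \cite{ccdv,ho}, and in quantum simulation \cite{lloyd,cstwz}. They replace the flow of $X_1+\dots+X_m$ by a finite sequence of flows of the individual $X_i$. Their accuracy is measured by the order $p$, and their cost by the number of factors. Two questions about high orders have remained open: how fast the number of factors must grow, and whether every order can be reached without running any flow backward.

For real durations, Creutz and Gocksch \cite{cg}, Yoshida \cite{yoshida}, and Suzuki \cite{suzuki} obtained all even orders by recursions that gain two orders at a time. The resulting formulas consist of $3^{p/2-1}$ or $5^{p/2-1}$ second-order steps. Solving the order conditions directly gives shorter formulas at low orders, but the number of these conditions is also exponential in $p$ \cite{bcm}. Berry et al. \cite{bacs} optimized over $p$ and obtained a simulation cost that depends on the error through $\exp(O(\sqrt{\log(1/\varepsilon)}))$. Polylogarithmic dependence is achieved by quantum signal processing \cite{lc} and by multiproduct formulas \cite{lkw}. These methods need ancillas with controlled operations, or linear combinations of products. For a single product, no subexponential bound in $p$ is known to the author.

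Sheng \cite{sheng} and Suzuki \cite{suzuki} showed that a real formula of order greater than two has a negative duration, so it cannot be applied to diffusion. Castella et al. \cite{ccdv} and Hansen and Ostermann \cite{ho} reached order $14$ with complex durations of positive real part. Blanes et al. \cite{bccm} showed that the recursions used there stop at order $14$, and reached order $16$ from a different starting method. To the author's knowledge, existence at all orders has remained open; see \cite{bccm,bcm}. The closest result is due to Beauchard, Laurent, and Marbach \cite{blm}, who related splitting to local controllability. They obtained every order when one flow has positive durations and the other has unrestricted complex durations.

The method of this paper comes from time-optimal control. Wang et al. \cite{wang} fix the sequence of arcs of a trajectory and regard its equality constraints as functions of the switching times. If the Jacobian matrix has full row rank, then the constraints can be restored after any small perturbation without changing that sequence. They use this fact to exclude optimality. A product formula is a trajectory of a switched system, and here the same fact is used to construct formulas. It cannot be applied to the full order conditions of a short formula, because their Jacobian matrix has more rows than columns. The main work is to replace them by a small system whose Jacobian matrix is well conditioned.

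Section \ref{sec:problem} states the two problems, and Section \ref{sec:perturb} gives a quantitative form of the perturbation argument. Sections \ref{sec:real} and \ref{sec:forward} solve the problems. Section \ref{sec:cost} treats accuracy and lower bounds. All proofs are collected in Appendix \ref{sec:proofs}. The contributions are listed below.
\begin{enumerate}
\item Exponential growth is unnecessary. Real formulas of order $p$ exist with $p^{O(\log p/\log\log p)}$ factors per summand (Theorem \ref{thm:real}). The corresponding cost of Hamiltonian simulation is given in Corollary \ref{cor:simulation}.
\item There is no order barrier for durations with positive real parts. Every order is reached inside every sector around the positive axis, with $p^{O(\log p)}$ factors (Theorem \ref{thm:forward}).
\item With unrestricted complex durations, an error $\varepsilon$ is reached with polylogarithmically many factors (Theorem \ref{thm:polylog}). In the other direction, order $p$ requires more than $p^2/8$ factors (Theorem \ref{thm:lower}).
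\end{enumerate}

\section{Problem Formulation}\label{sec:problem}

Write $[n]=\{1,\dots,n\}$. The constants $C$ and those in $O(\cdot)$ are absolute unless a dependence is indicated. Let $\A$ be the algebra of formal power series in noncommuting variables $X_1,\dots,X_m$, where $m\geq2$. Let $\A_{>p}$ be the ideal of series with no terms of degree at most $p$. Put $H=X_1+\dots+X_m$.

\begin{definition}\label{def:formula}
A \textit{formula} with $N$ factors, \textit{switching law} $(i_1,\dots,i_N)\in[m]^N$, and \textit{durations} $a_1,\dots,a_N\in\Cx$ is
\begin{equation}
S=\e^{a_NX_{i_N}}\cdots\e^{a_1X_{i_1}}.
\end{equation}
It has \textit{order} $p$ if $S-\e^H\in\A_{>p}$. It is \textit{real} if all $a_j$ are real. Its \textit{length} is $\max_{i\in[m]}\sum_{j:i_j=i}\abs{a_j}$. The formula with durations $\gamma a_j$ is denoted by $S(\gamma)$.
\end{definition}

Thus a formula of order $p$ satisfies $S(t)=\e^{tH}+O(t^{p+1})$ for every choice of bounded operators $X_i$, with a constant depending on $S$ and the $X_i$. Products and inverses of formulas are formulas. The Lie--Trotter formula $T=\e^{X_m}\cdots\e^{X_1}$ has order $1$ and length $1$.

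\begin{problem}\label{prob:growth}
Must the number of factors of a real formula of order $p$ grow exponentially in $p$?
\end{problem}

\begin{problem}\label{prob:forward}
Is there, for every $p$, a formula of order $p$ whose durations all have positive real parts?
\end{problem}

Two classical inequalities are used \cite{be}. Let $g$ be a polynomial of degree at most $r$ with complex coefficients, and let $\norm{g}_I$ be its maximum modulus on a segment $I$ of length $\ell$. Markov's inequality is the first line below. The second follows from it by Taylor expansion, for $u\in I$ and complex $\xi$ with $\abs{\xi}\leq\ell/(2r^2)$:
\begin{equation}\label{eq:markov}
\begin{gathered}
\norm{g'}_I\leq2r^2\ell^{-1}\norm{g}_I,\\
\abs{g(u+\xi)-g(u)}\leq4r^2\ell^{-1}\abs{\xi}\norm{g}_I.
\end{gathered}
\end{equation}
Chebyshev's inequality gives, for real $x$ with $\abs{x}\geq1$,
\begin{equation}\label{eq:chebyshev}
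\abs{g(x)}\leq(2\abs{x})^r\norm{g}_{[-1,1]}.
\end{equation}

\section{Perturbation Under a Fixed Switching Law}\label{sec:perturb}

Each adjustable duration contributes one column to the Jacobian matrix. The first lemma selects good columns. The second replaces the implicit function theorem used in \cite{wang} by a statement with an explicit radius. Both are standard.

\begin{lemma}\label{lem:columns}
Let $\mathcal{V}$ be a real or complex space of dimension $D$, and let $\mathcal{K}$ be a compact set that spans $\mathcal{V}^*$. There are $v_1,\dots,v_D\in\mathcal{K}$ and a basis $F^1,\dots,F^D$ of $\mathcal{V}$ such that $v_j(F^i)=\delta_{ij}$ and $\abs{v(F^i)}\leq1$ for all $v\in\mathcal{K}$.
\end{lemma}

\begin{lemma}\label{lem:zero}
Let $\Psi$ be a continuous map from the ball $\norm{\xi}_\infty\leq\rho$ of $\R^D$ or $\Cx^D$ to the same space. If $\norm{\Psi(\xi)-\xi}_\infty\leq\rho$ on the ball, then $\Psi$ has a zero.
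\end{lemma}

A factor can be repeated or inverted, but it cannot be given a fractional weight. The next proposition shows that such weights can be traded for small changes of durations. It is related to the construction of equal-weight designs by topological arguments \cite{kane}.

\begin{proposition}\label{prop:weights}
Let $\mathcal{V}$ be a $D$-dimensional space of tuples $F=(F_\nu)_{\nu\in[n]}$ of real polynomials of degree at most $r$ that vanish at $0$. Give it the norm $\norm{F}=\max_\nu\norm{F_\nu'}_{[0,1]}$. For every linear functional $\psi$ of norm at most $1/(8r^2D)$, there are $\nu_j\in[n]$ and $u_j,u_j'\in[-1,2]$ such that
\begin{equation}\label{eq:weights}
\psi(F)=\sum_{j=1}^D\left(F_{\nu_j}(u_j')-F_{\nu_j}(u_j)\right),\quad\forall F\in\mathcal{V}.
\end{equation}
\end{proposition}

\section{Formulas With Real Durations}\label{sec:real}

Given a formula $S$ of order $q$, the aim is to realize its residual $S^{-1}\e^H$ by copies of $S$ itself. Recursive correction of a residual is familiar from the Solovay--Kitaev algorithm \cite{dn}, which works in a fixed dimension. Here the formula must be the same for all operators.

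\subsection{Adding Logarithms With Integer Powers}

The following lemma is a version of the classical recursion \cite{cg,yoshida,suzuki} that uses integer exponents only.

\begin{lemma}\label{lem:integer}
For each integer $K\geq1$ there is an integer $M\geq1$ with the following property. For all $g_1,\dots,g_d\in1+\A_{>q}$, some product of at most $2^{K^2}d$ factors $g_j^{\pm1}$ equals $\exp(M\sum_j\log g_j)$ modulo $\A_{>Kq}$.
\end{lemma}

\begin{example}
For $K=2$, one can take $M=2$ and the product $(g_1\cdots g_d)^4(g_1^2\cdots g_d^2)^{-1}$.
\end{example}

\subsection{Multiplying the Order}

The logarithm of the residual is a linear combination of logarithms of available formulas. This is extrapolation in the step size, as in \cite{lkw}. Proposition \ref{prop:weights} removes the weights from the combination, and Lemma \ref{lem:integer} turns it into a single product.

\begin{proposition}\label{prop:multiply}
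Let $S$ be a real formula of order $q\geq1$, let $K\geq2$ be an integer, and put $r=Kq$. Some product of at most $600\cdot2^{K^2}r^{10}$ formulas $S(\gamma)^{\pm1}$, with $\gamma\in[-2,2]$, has order $r$.
\end{proposition}

For $p\geq16$, write $\varphi(p)=(\log p)^2/\log\log p$. The answer to Problem \ref{prob:growth} is negative.

\begin{theorem}[Short Real Formulas]\label{thm:real}
For all $m\geq2$ and $p\geq16$, there is a real formula of order $p$ with at most $m\e^{C\varphi(p)}$ factors and length at most $\e^{C\varphi(p)}$.
\end{theorem}

\begin{remark}
For large $p$, these formulas have far fewer durations than there are order conditions. Counting order conditions therefore gives no lower bound on the number of factors.
\end{remark}

\section{Formulas With Forward Complex Durations}\label{sec:forward}

For $0<\theta\leq\pi/2$, let $\Sigma_\theta=\{a\neq0:\abs{\arg a}<\theta\}$. Inverses are no longer available, so the construction of Section \ref{sec:real} does not apply.

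\subsection{Existence at Every Order}

\begin{proposition}\label{prop:exist}
For all $m$, $q$, and $\theta$, there is a formula of order $q$ with all durations in $\Sigma_\theta$.
\end{proposition}

The proof finds a nearly constant complex control that reaches $\e^H$ and has a Jacobian matrix of full row rank. It then discretizes the control and corrects the durations. The control is obtained by symmetrization over roots of unity, in the spirit of \cite{sussmann,blm}. This answers Problem \ref{prob:forward}, but gives no useful bound on the number of factors.

\subsection{Doubling the Order in a Thin Sector}

For an integer $q$ and $2/q\leq w\leq1/144$, define
\begin{equation}
\begin{gathered}
\mathcal{Q}=\operatorname{span}_{\Cx}\{\gamma^k:q<k\leq2q\},\\
\Omega=\{\gamma\in\Cx:\operatorname{dist}(\gamma,[1/36,1])\leq w\}.
\end{gathered}
\end{equation}
Although $\Omega$ is thin, positive combinations of evaluations on $\Omega$ produce every functional on $\mathcal{Q}$. They take the place of inverses.

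\begin{lemma}\label{lem:positive}
Let $q$ exceed a suitable absolute constant, and put $\Lambda=q^5\e^{2/w}$. Give $\mathcal{Q}$ the maximum norm on $\Omega$. Every linear functional on $\mathcal{Q}$ of norm at most $1/\Lambda$ is a convex combination of at most $2q+1$ evaluations at points of $\Omega$.
\end{lemma}

\begin{proposition}\label{prop:double}
There is an absolute constant $q_*$ such that the following holds for $q\geq q_*$ and $2/q\leq w\leq1/144$. There are nonzero $\gamma_1,\dots,\gamma_N$ with
\begin{equation}
N\leq q^{32}\e^{4/w},\qquad\abs{\arg\gamma_j}\leq228w,
\end{equation}
such that $S(\gamma_N)\cdots S(\gamma_1)$ has order $2q$ whenever $S$ has order $q$.
\end{proposition}

A doubling can thus be done with an angle of order $1/q$, and these angles are summable along the recursion.

\begin{theorem}[Short Forward Formulas]\label{thm:forward}
For all $m\geq2$, $0<\theta\leq\pi/2$, and $p\geq2$, there is a formula of order $p$ with at most $\exp(C_{m,\theta}\log^2p)$ factors and all durations in $\Sigma_\theta$.
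\end{theorem}

\begin{remark}
If each $X_i$ generates a semigroup that is analytic and contractive on $\Sigma_\theta$, then the resulting $S(t)$ is a well-defined contraction for every $t>0$. This holds however small $\theta$ is.
\end{remark}

\section{Applications and Limits}\label{sec:cost}

\subsection{Hamiltonian Simulation}

\begin{corollary}\label{cor:simulation}
Let $H_1,\dots,H_m$ be bounded self-adjoint operators. Let $\tau=t\sum_i\norm{H_i}\geq1$, $0<\varepsilon\leq1$, and $p=\max\{16,\lceil\log(\tau/\varepsilon)\rceil\}$. Then $\e^{-\ii t\sum_iH_i}$ is within $\varepsilon$, in operator norm, of a product of at most $m\tau\e^{C\varphi(p)}$ unitaries $\e^{-\ii t_jH_{i_j}}$. The real times $t_j$ and the indices $i_j$ depend only on $m$, $t$, $\tau$, and $\varepsilon$.
\end{corollary}

The overhead $\exp(O(\sqrt{\log(\tau/\varepsilon)}))$ obtained from Suzuki's formulas \cite{bacs} is thereby reduced to $\exp(o((\log\log(\tau/\varepsilon))^2))$.

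\subsection{Unrestricted Complex Durations}

If only a small error is required, and not an exact order, complex durations allow a polynomial bound.

\begin{theorem}\label{thm:polylog}
For all $m\geq2$ and $0<\varepsilon\leq1$, there is a formula $S$ of length at most $C$, with at most $Cm\log^6(2/\varepsilon)$ factors, such that $\norm{S-\e^H}\leq\varepsilon$ for all elements $X_i$ of a complex unital Banach algebra with $\sum_i\norm{X_i}\leq1$.
\end{theorem}

This proof does not use Section \ref{sec:perturb}. By backward error analysis, as in \cite{bg}, the product is identified with the solution of a holomorphic differential equation. The path of integration is then moved into a region where the step size is exponentially small.

\subsection{A Lower Bound}

The next bound adapts the classical argument for the number of nodes of a cubature rule.

\begin{theorem}\label{thm:lower}
Every formula of order $p\geq1$, real or complex, has more than $p^2/8$ factors.
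\end{theorem}

\section{Conclusion}

High-order product formulas do not need exponentially many factors, and durations with positive real parts impose no order barrier. In both cases the order is raised by solving a small system of scalar equations through perturbations of the durations under a fixed switching law.

The true growth rate is not determined here. For real formulas it lies between $p^2/8$ and $p^{O(\log p/\log\log p)}$. It also remains open whether Theorem \ref{thm:polylog} holds with real durations. The results are asymptotic: the constants are large, and no advantage is claimed at the orders used in practice.

\onecolumn
\appendices

\section{Proofs of Propositions and Theorems}\label{sec:proofs}

\subsection{Proofs in Section \ref{sec:perturb}}

\begin{proof}[Proof of Lemma \ref{lem:columns}]
Choose $v_1,\dots,v_D\in\mathcal{K}$ to maximize $\abs{\det(v_1,\dots,v_D)}$, and let $(F^i)$ be the dual basis. By Cramer's rule, $v(F^i)$ is the determinant with $v_i$ replaced by $v$, divided by the maximal one.
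\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zero}]
The map $\xi\mapsto\xi-\Psi(\xi)$ sends the ball into itself. By Brouwer's theorem it has a fixed point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weights}]
The functionals $F\mapsto F_\nu'(u)$, with $\nu\in[n]$ and $u\in[0,1]$, span $\mathcal{V}^*$. Lemma \ref{lem:columns} gives pairs $(\nu_j,u_j)$ and a basis with $(F^i_{\nu_j})'(u_j)=\delta_{ij}$ and $\norm{F^i}\leq1$. Define
\begin{equation}
\Psi_i(\xi)=\sum_{j=1}^D\left(F^i_{\nu_j}(u_j+\xi_j)-F^i_{\nu_j}(u_j)\right)-\psi(F^i).
\end{equation}
The Jacobian matrix of $\Psi$ at $0$ is the identity. Let $\norm{\xi}_\infty\leq\rho=1/(4r^2D)$. Apply \eqref{eq:markov} to $(F^i_{\nu_j})'$ and integrate. Each summand then differs from its linear part by at most $2r^2\rho^2$. Hence $\abs{\Psi_i(\xi)-\xi_i}\leq2r^2D\rho^2+\rho/2=\rho$. Lemma \ref{lem:zero} gives a zero $\xi$, and \eqref{eq:weights} holds with $u_j'=u_j+\xi_j$.
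\end{proof}

\subsection{Proofs in Section \ref{sec:real}}

\begin{proof}[Proof of Lemma \ref{lem:integer}]
Treat $Y_j=\log g_j$ as free variables, and put $Z=\sum_jY_j$. For positive integers $n$, define
\begin{equation}
U_1(n)=g_1^n\cdots g_d^n,\qquad U_k(n)=U_{k-1}(n)^{2^k}\,U_{k-1}(2n)^{-1}\quad(k\geq2).
\end{equation}
Then $U_k(n)$ is obtained from $U_k(1)$ by the substitution $Y_j\mapsto nY_j$. The claim is that
\begin{equation}
\log U_k(n)=M_knZ+\sum_{l>k}n^lZ_{k,l},
\end{equation}
where $Z_{k,l}$ is homogeneous of degree $l$ in the $Y_j$, $M_1=1$, and $M_k=(2^k-2)M_{k-1}$. This is clear for $k=1$. In the induction step, the linear terms of the two logarithms commute. All brackets in the Baker--Campbell--Hausdorff formula therefore have degree greater than $k$. The term of degree $k$ is $(2^kn^k-(2n)^k)Z_{k-1,k}=0$, which proves the claim.

The product $U_K(1)$ has $d\prod_{k=2}^K(2^k+2)\leq2^{K^2}d$ factors. Since $Y_j\in\A_{>q}$, every $Z_{K,l}$ lies in $\A_{>Kq}$. Take $M=M_K$.
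\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:multiply}]
All identities are taken modulo $\A_{>r}$. Write $\log S(h)=hH+\sum_{k>q}h^kE_k$, with $E_k$ homogeneous of degree $k$. Define
\begin{equation}
R(h,u)=S^{-1}\,S(1-u)\exp\Big(uH+u\sum_{k>q}h^{k-1}E_k\Big).
\end{equation}
Then $R(h,u)\in1+\A_{>q}$, $R(h,0)=1$, and $R(0,1)=S^{-1}\e^H$. For every positive integer $\nu$,
\begin{equation}\label{eq:available}
R(u/\nu,u)=S^{-1}\,S(1-u)\,S(u/\nu)^\nu.
\end{equation}
Let $\mathcal{V}$ be the space of real polynomials $F(h,u)$ of total degree at most $r$ that are divisible by $u$. Its dimension is $D\leq r^2$. The coefficient of every word in $\log R(h,u)$ belongs to $\mathcal{V}$. Identify $F$ with the tuple $F_\nu(u)=F(u/\nu,u)$, $\nu\in[16r^4]$. This is injective, since a nonzero $F$ cannot vanish on more than $r$ lines. Use the norm of Proposition \ref{prop:weights}.

Firstly, $\abs{F(0,1)}\leq2\norm{F}$. To see this, put $g(h)=F(h,1)$ and $I=[0,1/(4r^2)]$. Then $\abs{g(1/\nu)}=\abs{F_\nu(1)}\leq\norm{F}$ for $\nu\in[16r^4]$. Every point of $I$ is within $1/(16r^4)$ of some $1/\nu$ with $4r^2\leq\nu\leq16r^4$. By \eqref{eq:markov}, $\norm{g'}_I\leq8r^4\norm{g}_I$. Hence $\norm{g}_I\leq\norm{F}+\frac12\norm{g}_I$, which gives the bound.

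Secondly, let $M$ be given by Lemma \ref{lem:integer}. The functional $\psi(F)=F(0,1)/(16r^4M)$ has norm at most $1/(8r^4)\leq1/(8r^2D)$. Apply \eqref{eq:weights} to every coefficient of $\log R$. This gives
\begin{equation}
\log R(0,1)=16r^4M\sum_{j=1}^{2D}\log g_j,
\end{equation}
where each $g_j$ is of the form $R(u/\nu,u)^{\pm1}$ with $u\in[-1,2]$ and $\nu\in[16r^4]$. By \eqref{eq:available}, $g_j$ is a product of at most $18r^4$ formulas $S(\gamma)^{\pm1}$ with $\abs{\gamma}\leq2$.

Finally, let $U$ be the product given by Lemma \ref{lem:integer} for $g_1,\dots,g_{2D}$. Then $SU^{16r^4}=SR(0,1)=\e^H$. The number of copies of $S$ used is at most $1+16r^4\cdot2^{K^2}\cdot2r^2\cdot18r^4\leq600\cdot2^{K^2}r^{10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $K=\lceil\sqrt{\log_2p}\,\rceil$ and $J=\lceil\log p/\log K\rceil$. Then $K\geq2$, $2^{K^2}\leq p^4$, and $J=O(\log p/\log\log p)$. Start from $T$ and apply Proposition \ref{prop:multiply} $J$ times. The final order is $K^J\geq p$, and every order that occurs is at most $Kp\leq p^2$. Each application multiplies the number of factors by at most $600p^{24}$ and the length by at most $1200p^{24}$. Since $(1200p^{24})^J\leq\e^{C\varphi(p)}$, the theorem follows.
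\end{proof}

\subsection{Proofs in Section \ref{sec:forward}}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Work modulo $\A_{>q}$. Let $\mathfrak{g}$ be the complex Lie algebra generated by the $X_i$. For a list $u=(u^1,\dots,u^n)$ of vectors in $\Cx^m$, put
\begin{equation}
E(u)=\exp\Big(\sum_iu_i^nX_i\Big)\cdots\exp\Big(\sum_iu_i^1X_i\Big)\in\exp\mathfrak{g},
\end{equation}
and let $V(u)\subset\mathfrak{g}$ be the image of $\dd E(u)\,E(u)^{-1}$. Call $u$ \textit{regular} if $V(u)=\mathfrak{g}$, that is, if the Jacobian matrix has full row rank.

Firstly, regular lists exist. Choose $u$ with $\dim V(u)$ maximal among all lists. If a list with product $g$ is appended to $u$, the new image contains $\Ad_gV(u)$, and so equals it. Appending a zero vector as well adds every $X_i$ to the image. By maximality, $X_i\in\Ad_gV(u)$. Thus $V(u)$ contains $\Ad_{g^{-1}}X_i$ for every product $g$ of exponentials. Differentiating in the durations shows that $V(u)$ contains all iterated brackets, so $u$ is regular.

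The regular lists with $n$ entries form a nonempty Zariski-open set, which is dense. Hence there is a regular list $(\mathbf{1}+v)/n$ with $\norm{v}_\infty<\sin\theta$, where all coordinates of $\mathbf{1}$ equal $1$. Its coordinates lie in $\Sigma_\theta$.

Secondly, the endpoint can be made exact. Put $E_v(\lambda)=E((\mathbf{1}+\lambda v)/n)$, so that $E_v(0)=\e^H$. Suppose that, for all $\lambda$, the difference $E_v(\lambda)-\e^H$ has no terms of degree less than $d$, where $1\leq d\leq q$. This holds for $d=1$. Its part $R(\lambda)$ of degree $d$ is a polynomial in $\lambda$ of degree at most $d$, with $R(0)=0$. Let $\omega=\e^{2\pi\ii/(q+1)}$. Replace $v$ by the concatenation $(v,\omega v,\dots,\omega^qv)$ and $n$ by $(q+1)n$. The new difference has no terms of degree less than $d$, and its part of degree $d$ is
\begin{equation}
(q+1)^{-d}\sum_{j=0}^qR(\omega^j\lambda)=0.
\end{equation}
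At $\lambda=1$ the new list is regular, because its first block is a nonzero multiple of a regular list. Also, $\norm{v}_\infty$ is unchanged. After $q$ replacements, one has a regular list $u$ with coordinates in $\Sigma_\theta$ and $E(u)=\e^H$.

Thirdly, define $E^{(k)}$ by replacing each factor $\exp(\sum_iu_i^lX_i)$ of $E$ by $(\prod_i\e^{u_i^lX_i/k})^k$. Then $E^{(k)}$ takes values in $\exp\mathfrak{g}$ and converges to $E$ uniformly on compact sets. Identify $\mathfrak{g}$ with $\Cx^D$, and let $B$ be a right inverse of the differential of $\log E$ at $u$. Choose $\rho$ so small that, for $\norm{\xi}_\infty\leq\rho$, the coordinates of $u+B\xi$ lie in $\Sigma_\theta$ and $\norm{\log E(u+B\xi)-H-\xi}_\infty\leq\rho/2$. For large $k$, Lemma \ref{lem:zero} applies to $\Psi(\xi)=\log E^{(k)}(u+B\xi)-H$. At a zero of $\Psi$, the formula $E^{(k)}(u+B\xi)$ has order $q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:positive}]
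Put $a=1/36$. Any $P\in\mathcal{Q}$ has the form $\gamma^{q+1}Q(\gamma)$ with $\deg Q<q$, and $\abs{Q}\leq2^{q+1}\norm{P}$ on $[1/2,1]$. The affine map of $[1/2,1]$ onto $[-1,1]$ sends $a$ to a point of modulus less than $3$. By \eqref{eq:chebyshev},
\begin{equation}\label{eq:small}
\abs{P(a)}\leq(12a)^{q+1}\norm{P}\leq3^{-q}\norm{P}.
\end{equation}
Every point of $\Omega$ lies on a horizontal segment in $\Omega$ of length greater than $1/2$. Hence \eqref{eq:markov} gives $\norm{P'}\leq16q^2\norm{P}$.

Suppose that $\re P\leq1$ on $\Omega$. Then $f=2-P$ has positive real part, and the Schwarz lemma gives $\abs{f'(z)}\leq2\abs{f(z)}/\operatorname{dist}(z,\partial\Omega)$. Write a point of $\Omega$ as $x+\zeta$, with $x\in[a,1]$ and $\abs{\zeta}\leq w$. Integrate $f'/f$ from $a$ to $x$, and then to $x+\tau\zeta$, where $\tau=1-1/(32q^2)$. The result is
\begin{equation}
\abs{f(x+\tau\zeta)}\leq\e^{2/w}(1-\tau)^{-2}\abs{f(a)}.
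\end{equation}
Moreover, $\abs{P(x+\zeta)-P(x+\tau\zeta)}\leq\norm{P}/2$. Together with \eqref{eq:small}, this gives
\begin{equation}
\norm{P}\leq4+2048\,q^4\e^{2/w}\left(2+3^{-q}\norm{P}\right).
\end{equation}
Since $\e^{2/w}\leq\e^q$ and $\e<3$, it follows for large $q$ that $\norm{P}\leq\Lambda$. By positive homogeneity, $\max_\Omega\re P\geq\norm{P}/\Lambda$ for all $P\in\mathcal{Q}$.

If $\norm{\psi}\leq1/\Lambda$, then $\re\psi(P)\leq\max_\Omega\re P$ for all $P$. By the separation theorem, $\psi$ lies in the compact convex hull of the evaluations. Carath\'eodory's theorem in real dimension $2q$ bounds the number of points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:double}]
Firstly, reduce the order conditions. For steps $\gamma_1,\dots,\gamma_N$, put $s_j=\gamma_1+\dots+\gamma_j$ and $s_0=0$. Write $S(\gamma)=\e^{\gamma H}+\sum_{k>q}\gamma^kR_k$, with $R_k$ homogeneous of degree $k$. Modulo $\A_{>2q}$,
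\begin{equation}
S(\gamma_N)\cdots S(\gamma_1)=\e^{s_NH}+\sum_{j=1}^N\sum_{k>q}\gamma_j^k\,\e^{(s_N-s_{j-1}-\gamma_j)H}R_k\,\e^{s_{j-1}H}.
\end{equation}
The double sum vanishes modulo $\A_{>2q}$ if
\begin{equation}\label{eq:moments}
\sum_{j=1}^N\gamma_j^ks_{j-1}^l=0,\qquad q<k\leq2q,\quad0\leq l<q.
\end{equation}
These equations are homogeneous. It suffices to solve them with all steps within $2w$ of $[1/36,1]$. Indeed, the steps and their nonzero sum then have arguments of modulus at most $\arcsin(72w)\leq114w$, and division by $s_N$ finishes the proof.

Secondly, construct an approximate solution. Apply Lemma \ref{lem:columns} to the functionals $P\mapsto P'(\eta)$, $\eta\in\Omega$. It gives $\eta_1,\dots,\eta_q\in\Omega$ and a basis $P_1,\dots,P_q$ of $\mathcal{Q}$ with $P_i'(\eta_k)=\delta_{ik}$ and $\norm{P_i'}\leq1$. Since $\Omega$ is convex with diameter at most $1$, \eqref{eq:small} gives $\norm{P_i}\leq2$. By Lemma \ref{lem:positive}, there are convex weights $c_k$ and points $\zeta_k\in\Omega$ with
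\begin{equation}
-\frac1{q\Lambda}\sum_{k=1}^qP(\eta_k)=\sum_{k=1}^{2q+1}c_kP(\zeta_k),\qquad\forall P\in\mathcal{Q}.
\end{equation}
Let $\mu=q^9$. Form a \textit{block} of steps from $\mu$ copies of each $\eta_k$ and $\lfloor\mu q\Lambda c_k\rfloor$ copies of each $\zeta_k$, in any fixed order. The block has $n$ steps, with $\mu q\leq n\leq2\mu q\Lambda$. The sum of $P_i$ over the block comes from rounding only, so it is $O(q)$. The sum $\Delta$ of the steps satisfies $\abs{\Delta}\geq n/72$. Concatenate $B=\lceil\Lambda q^{11}\rceil$ blocks, indexed by $b=0,\dots,B-1$. For large $q$, the number of steps is $N=nB\leq4\Lambda^2q^{21}\leq q^{32}\e^{4/w}$.

Thirdly, perturb the steps while keeping their sequence fixed. Let $\phi_0,\dots,\phi_{q-1}$ be the orthonormal Legendre polynomials on $[0,1]$, which satisfy $\abs{\phi_l}\leq\sqrt{2q}$ there. For $\xi=(\xi_{il})\in\Cx^{q\times q}$ with $\norm{\xi}_\infty\leq\rho=q^{-7}$, put $y_i=\sum_l\xi_{il}\phi_l$. Then $\abs{y_i}\leq\delta=2q^{-11/2}$ on $[0,1]$. In block $b$, replace the $\mu$ copies of each $\eta_i$ by $\eta_i+y_i(b/B)$. Since $\delta\leq w$, all steps stay within $2w$ of $[1/36,1]$. The system \eqref{eq:moments} is equivalent to $\Psi(\xi)=0$, where
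\begin{equation}
\Psi_{il}(\xi)=\frac1{\mu B}\sum_{j=1}^NP_i(\gamma_j)\,\phi_l\Big(\frac{s_{j-1}}{B\Delta}\Big).
\end{equation}
By \eqref{eq:markov}, $P_i(\gamma_j)=O(1)$, and
\begin{equation}\label{eq:block}
\frac1\mu\sum_{j\in\text{block }b}P_i(\gamma_j)=y_i(b/B)+O\left(q/\mu+q^3\delta^2\right)=y_i(b/B)+O(q^{-8}).
\end{equation}
At the start of block $b$, the argument of $\phi_l$ is $\sigma_b=b/B+O(\delta)$. Within the block it changes by $O(1/B)$. On an $O(\delta)$-neighborhood of $[0,1]$, which contains all these arguments, \eqref{eq:markov} gives $\phi_l=O(q^{1/2})$ and $\phi_l'=O(q^{5/2})$. Now make four successive replacements in $\Psi_{il}$.
\begin{enumerate}
\item Replacing the argument of $\phi_l$ by $\sigma_b$ costs $O\left((n/\mu)q^{5/2}/B\right)=O(q^{-15/2})$.
\item Replacing the block sum by $y_i(b/B)$ costs $O(q^{-15/2})$, by \eqref{eq:block}.
\item Replacing $\sigma_b$ by $b/B$ costs $O(q^{5/2}\delta^2)=O(q^{-17/2})$.
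\item Replacing the Riemann sum $B^{-1}\sum_by_i(b/B)\phi_l(b/B)$ by $\int_0^1y_i\phi_l=\xi_{il}$ costs $O(q^{5/2}\delta/B)=O(q^{-14})$.
\end{enumerate}
Hence $\norm{\Psi(\xi)-\xi}_\infty=O(q^{-15/2})$, which is at most $\rho$ for large $q$. Lemma \ref{lem:zero} gives a zero of $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forward}]
Fix an integer $q_0\geq\max\{q_*,4000/\theta\}$. Proposition \ref{prop:exist} gives a formula of order $q_0$ with durations in $\Sigma_{\theta/2}$. Its number of factors $N_0$ depends only on $m$ and $\theta$. Let $J=\lceil\log_2p\rceil$, and apply Proposition \ref{prop:double} successively with
\begin{equation}
q_j=2^jq_0,\qquad w_j=\frac2{q_j}+\frac\theta{1000J}\leq\frac1{144},\qquad j=0,\dots,J-1.
\end{equation}
The final order is at least $p$. The arguments of the durations change by at most $228\sum_jw_j\leq228\theta/500<\theta/2$. The number of factors is at most $N_0\left((q_0p)^{32}\e^{4000J/\theta}\right)^J\leq\exp(C_{m,\theta}\log^2p)$.
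\end{proof}

\subsection{Proofs in Section \ref{sec:cost}}

\begin{proof}[Proof of Corollary \ref{cor:simulation}]
Let $S$ be given by Theorem \ref{thm:real}, and let $L\geq1$ be its length. Put $n=\lceil\e L^2\tau\rceil$, $X_i=-\ii tH_i/n$, and $x=L\tau/n\leq1/(\e L)$. The parts of degree $k$ of $S$ and of $\e^H$ have norm at most $x^k/k!$. Therefore $\norm{S-\e^H}\leq2\sum_{k>p}x^k/k!\leq x^{p+1}$. Both operators are unitary, so
\begin{equation}
\norm{S^n-\e^{nH}}\leq nx^{p+1}=L\tau x^p\leq\tau\e^{-p}\leq\varepsilon.
\end{equation}
The formula $S^n$ has at most $m\tau\e^{C\varphi(p)}$ factors, after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polylog}]
Let $S_2(\gamma)=T(-\gamma/2)^{-1}T(\gamma/2)$. Then $S_2(-\gamma)=S_2(\gamma)^{-1}$, $\norm{S_2(\gamma)}\leq\e^{\abs{\gamma}}$, and $S_2(\gamma)=\e^{\gamma H}+O(\abs{\gamma}^2)$ for $\abs{\gamma}\leq1$. It suffices to find, for every large integer $p$, steps $\gamma_1,\dots,\gamma_N$ with $N=O(p^6)$, $\sum_j\abs{\gamma_j}=O(1)$, and $S_2(\gamma_N)\cdots S_2(\gamma_1)=\e^H+O(\e^{-p})$.

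Firstly, define the steps. Put
\begin{equation}
R(\zeta)=\frac{1+\zeta}{1+(1-1/p)\zeta},\qquad u(z)=\frac{\e^{-z^2/p^2}}{p\sqrt\pi}\,R(\e^{2\ii z})^p,\qquad s(z)=\int_0^zu.
\end{equation}
On $\abs{\zeta}\leq1$, one has $\abs{R}\leq2/(2-1/p)$. On $\abs{\zeta}\leq1+1/(2p)$, one has $\abs{R'}\leq4p$. Consequently,
\begin{equation}\label{eq:gauss}
u(z)=O\big(p^{-1}\e^{-(\re z)^2/p^2}\big),\qquad-p^{-2}\leq\im z\leq p+1.
\end{equation}
Let $\mathcal{Z}=\pi/2+\pi\Z$ and $\rho=1/(40p)$. Within $2\rho$ of $\mathcal{Z}$, one has $\abs{1+\e^{2\ii z}}\leq1/(8p)$. Hence $\abs{R(\e^{2\ii z})}\leq1/7$ and $u=O(7^{-p})$ there.

Let $L$ be the least element of $\mathcal{Z}$ above $2p^{3/2}$. Let $n=C_1p^4$, where the absolute integer $C_1$ is fixed below. Let $z_0<\dots<z_N$ be the points of $[-L,L]$ at which $x=n\sin z$ is an integer, and put $\gamma_j=s(z_j)-s(z_{j-1})$. Then $N=O(p^{11/2})$, and $\sum_j\abs{\gamma_j}=O(1)$ by \eqref{eq:gauss}.

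Secondly, embed the steps in a differential equation. Consider the simply connected set
\begin{equation}
\mathcal{D}=\{z:\abs{\re z}\leq L,\ 0\leq\im z\leq p,\ \operatorname{dist}(z,\mathcal{Z})\geq\rho\}.
\end{equation}
On $\mathcal{D}$, both $1/\cos z$ and $\tan z$ are $O(p)$. Fix $z\in\mathcal{D}$. On the disc of radius $p^{-2}$ about $z$, the cosine equals $(1+O(1/p))\cos z$. Hence $x$ is injective on this disc. If $C_1$ is large, its image contains the disc of radius $40p$ about $x(z)$. Regard $s$ as a function of $x$ on the latter disc. Let $\hat u(z)$ be the maximum of $\abs{u}$ on the former disc; it also obeys the bound in \eqref{eq:gauss}. Then
\begin{equation}
\abs{\dd s/\dd x}\leq\eta:=\frac{2\hat u(z)}{n\abs{\cos z}}=O(1/n).
\end{equation}
For a holomorphic function $G$ with values in the algebra, let $\Phi[G](x)$ be the propagator of $\dd Y/\dd x=GY$ from $x$ to $x+1$. Define
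\begin{equation}
W(x)=S_2\big(s(x+1)-s(x)\big),\qquad G_0=\frac{\dd s}{\dd x}H,\qquad G_{k+1}=G_k+W-\Phi[G_k].
\end{equation}
Then $G_1-G_0=O(\eta^2)$. Suppose that $G$ and $\tilde G$ are bounded by $2\eta$ on a disc and differ there by at most $d$. Shrink the radius by $20$. Cauchy's estimate bounds the difference of the terms $\int_x^{x+1}G-G(x)$ for $G$ and $\tilde G$ by $d/38$. The higher terms of the two Dyson series differ by at most $(\e^{2\eta}-1)d$. Hence $\Phi[G]-G$ and $\Phi[\tilde G]-\tilde G$ differ by at most $d/4$. By induction, on the disc of radius $2$ about $x(z)$,
\begin{equation}\label{eq:backward}
G_p=G_0+O(\eta^2),\qquad\Phi[G_p]=W+O(4^{-p}).
\end{equation}
The recursion does not involve the center $z$, so the local functions $G_p$ are analytic continuations of each other. They define a holomorphic equation near $\mathcal{D}$:
\begin{equation}\label{eq:ode}
\frac{\dd Y}{\dd z}=n\cos z\,G_p\,Y,\qquad n\cos z\,G_p=u(z)H+O\Big(\frac{\hat u(z)^2}{n\abs{\cos z}}\Big)=O(\hat u(z)).
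\end{equation}

Thirdly, compare the two arcs of $\partial\mathcal{D}$ from $-L+\ii\rho$ to $L+\ii\rho$. The propagators of \eqref{eq:ode} along them are equal. All partial propagators are $O(1)$, since $\int_{\partial\mathcal{D}}\hat u\abs{\dd z}=O(1)$.

On the lower arc, consider an interval $[z_{j-1},z_j]\subset\mathcal{D}$. By \eqref{eq:backward}, its propagator is $S_2(\gamma_j)+O(4^{-p})$. When $x$ decreases on the interval, this uses $S_2(\gamma)^{-1}=S_2(-\gamma)$. An interval that meets $\mathcal{D}$ has length at most $2p^{-2}$. Hence all other intervals, and the remaining pieces of the arc, lie within $3\rho/2$ of $\mathcal{Z}$. Their factors $S_2(\gamma_j)$ and their propagators are $1+O(7^{-p})$. The lower propagator is therefore $S_2(\gamma_N)\cdots S_2(\gamma_1)+O(N4^{-p})$.

On the upper arc, $\hat u=O(\e^{-4p})$ on the vertical sides, and $\abs{\cos z}\geq\sinh p$ on the top side. By \eqref{eq:ode}, the upper propagator is $\exp(H\int u\,\dd z)+O(\e^{-p})$. On the top side, $R(\e^{2\ii z})^p=1+O(\e^{-2p})$. The Gaussian factor of $u$ has integral $1$ along $\im z=p$, and its tails beyond $\pm L$ are $O(\e^{-4p})$. Thus $\int u\,\dd z=1+O(\e^{-p})$, and the upper propagator is $\e^H+O(\e^{-p})$. Since $N4^{-p}=O(\e^{-p})$, the proof is complete.
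\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Setting $X_3=\dots=X_m=0$ reduces the claim to $m=2$. A formula with $N$ factors defines a polygonal path $(\alpha,\beta)$ in $\Cx^2$ from $(0,0)$ to $(1,1)$, whose $j$th edge changes coordinate $i_j$ by $a_j$. The coefficients of the formula are the iterated integrals of this path. Those of $\e^H$ are the iterated integrals of the diagonal segment. By the shuffle identity \cite{reutenauer}, $\int\alpha^k\beta^l\dd\alpha$ and $\int\alpha^k\beta^l\dd\beta$ are universal linear combinations of iterated integrals of degree $k+l+1$. Hence, for every polynomial $P$ of degree at most $p$, the form
\begin{equation}
\omega=P_\alpha\,\dd\alpha-P_\beta\,\dd\beta
\end{equation}
has the same integral along both paths.

Let $d=\lfloor(p-1)/2\rfloor$, and suppose that $N\leq(d+1)(d+2)/2$. At most $N-1$ vertices lie off the line $\alpha=\beta$, so a nonzero polynomial $Q$ of degree at most $d$ vanishes at all of them. After division by a power of $\alpha-\beta$, one may assume that $Q(t,t)\not\equiv0$. Take $P=(\alpha-\beta)Q\bar Q$, where $\bar Q$ has the conjugate coefficients. On each edge, $\omega=\pm\dd P$, and $P$ vanishes at every vertex. The integral along the polygon is therefore $0$. Along the diagonal it is $2\int_0^1\abs{Q(t,t)}^2\dd t>0$, a contradiction. Hence $N>(d+1)(d+2)/2\geq p^2/8$.
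\end{proof}

\end{document}
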